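\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\PP{\mathbf{P}}
\def\OO{\mathcal{O}}
\def\FF{\mathbb{F}}
\def\kk{\overline{\mathbb{F}}_p}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cW{\mathcal{W}}
\def\Fr{\mathrm{Fr}}
\def\ch{\mathrm{ch}}
\def\Hom{\mathrm{Hom}}

\title[The Brill--Noether theorem over a finite field]{The Brill--Noether theorem over a finite field, up to a logarithmic factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Brill--Noether non-existence theorem for curves over a fixed finite field, up to a factor logarithmic in the genus. We also show that in every large genus $g$ there is a curve over $\FF_2$ whose theta divisor has multiplicity $O(\sqrt{g\log g})$ at all geometric points. The curves are multisections of elliptic surfaces with conjugate multiple fibres.
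\end{abstract}

\maketitle
\setcounter{section}{-1}
\section{Introduction}

Brill--Noether theory determines which linear series an algebraic curve is forced to carry. For a smooth curve $X$ of genus $g$ over an algebraically closed field, let $W^r_d(X)$ be the variety of line bundles of degree $d$ with at least $r+1$ sections, and set
$$\rho(g,r,d):=g-(r+1)(g-d+r).$$
If $\rho(g,r,d)\geq 0$, then $W^r_d(X)\neq \emptyset$ for every curve \cite{KL}. The Brill--Noether theorem is the converse statement: if $(r+1)(g-d+r)>g$, then there is a curve of genus $g$ with $W^r_d(X)=\emptyset$. It is due to Griffiths and Harris \cite{GH} and holds in every characteristic, see \cite{Os}.

\vskip 3pt

The curves with this property form a dense open subset of $\cM_g$. This says nothing about the finitely many curves of genus $g$ defined over a given finite field, all of which could be very special. The \emph{Brill--Noether problem over a finite field} asks how much of the theorem survives when the field of definition is fixed and the genus grows. It is enough to treat the prime fields $\FF_p$. Throughout the paper, only the curve has to be defined over $\FF_p$; line bundles and the loci $W^r_d(X)$ are always taken over $\kk$. Our main result is that the theorem survives up to a logarithm.

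\begin{thm}\label{main}
Let $p$ be a prime and let $g$ be sufficiently large in terms of $p$. For all $r,d\geq 0$ such that
$$(r+1)(g-d+r)\geq 10p^3\, g\log_p g,$$
there is a smooth curve $X$ of genus $g$ over $\FF_p$ with $W^r_d(X)=\emptyset$.
\end{thm}

The central case is $d=g-1$. By the Riemann singularity theorem \cite{Ke}, the number $h^0(X,A)$ is then the multiplicity of the theta divisor at the point $A$.

\begin{thm}\label{theta}
Let $p$ be a prime and let $g$ be sufficiently large in terms of $p$. There is a smooth curve $X$ of genus $g$ over $\FF_p$ such that every line bundle $A$ of degree at most $g-1$ satisfies
$$h^0(X,A)\leq \frac{p}{3}\sqrt{g\log_p g}.$$
\end{thm}

On every curve the theta divisor has a point of multiplicity at least $\lfloor \sqrt g\rfloor$. Thus the least possible value of its maximal multiplicity, among curves of genus $g$ over a fixed finite field, is $g^{\frac12+o(1)}$. We know of no earlier bound of the form $O(g^{1-\epsilon})$, even along a sequence of genera. On the other hand, we do not prove that there are Brill--Noether general curves of large genus over $\FF_p$. The curve in Theorem \ref{main} depends on $r$ and $d$, and the theorem has content only when $r$ and $g-d+r$ are at least of order $\log g$.

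\vskip 4pt

Smooth curves satisfying the Brill--Noether theorem were first found by Lazarsfeld \cite{Laz} on $K3$ surfaces. Examples over $\mathbb Q$ in every genus were given by Arbarello, Bruno, Farkas and Sacc\`a \cite{ABFS} on rational surfaces, and by Farkas and Tarasca \cite{FT}, following Treibich \cite{Tr}, on elliptic ruled surfaces. The constructions on rational and on decomposable ruled surfaces both need a point of large order on an elliptic curve. When their data are defined over $\FF_p$, this order is at most $(\sqrt p+1)^2$. The resulting curves then have bounded gonality, so their theta divisors have points of multiplicity linear in $g$. Over a fixed finite field, the curves with many points of \cite{EHKPWZ} have no pencils of small degree defined over the ground field, see also \cite{FGH} for upper bounds on the gonality. These results do not address linear series of large rank over $\kk$.

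\vskip 4pt

Our approach goes through curves of prescribed gonality. For $d\leq g-1$, put
$$\rho_k(g,r,d):=\max_{0\leq \ell\leq r}\bigl\{\rho(g,r-\ell,d)-\ell k\bigr\}.$$
By the work of Pflueger \cite{Pf} and Jensen--Ranganathan \cite{JR}, a general complex $k$-gonal curve has $W^r_d(X)\neq\emptyset$ if and only if $\rho_k(g,r,d)\geq 0$. Farkas, Feyzbakhsh and Rojas \cite{FFR} showed that such curves can be found on elliptic $K3$ surfaces and on Halphen surfaces; theirs is the earlier work closest to ours. We obtain Pflueger's bound over $\FF_p$, for infinitely many $k$, with an error independent of the genus.

\begin{thm}\label{hurwitz}
Let $s$ be an odd integer which is sufficiently large in terms of $p$, and set $k:=\frac{p^s+1}{p+1}$. For every $g\geq 9psk$ there is a smooth curve $X$ of genus $g$ over $\FF_p$, endowed with a map $X\to\PP^1$ of degree $k$, such that for all $r\geq 0$ and $d\leq g-1$,
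$$W^r_d(X)\neq \emptyset\ \Longrightarrow\ \rho_k(g,r,d)\geq -\frac{(s-2)k^2}{8}.$$
\end{thm}

We now describe the surface on which these curves lie. It is a quotient
$$\pi: S:=(E\times Y)/G\longrightarrow Y/G=\PP^1,$$
where $E$ is a supersingular elliptic curve over $\FF_p$, the subgroup $G\subseteq E$ is geometrically cyclic of order $k$, and $Y\to \PP^1$ is a $G$-cover totally ramified over one closed point of degree $s$. The fibration $\pi$ has $s$ conjugate fibres of multiplicity $k$, so the degree of every multisection is divisible by $k$, even over $\kk$. This divisibility replaces the hypothesis on the Picard group made in \cite{Laz} and \cite{FFR}. The torsion point of large order is only defined over $\FF_{p^s}$, whereas $S$ is defined over $\FF_p$. The cost is that $K_S$ is numerically a sum of about $s\approx \log_p k$ fibres, and this is where the logarithm enters.

\vskip 3pt

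Let $\varphi:X\to \PP^1$ be the normalization of a multisection $C\subseteq S$ of degree $k$. As in \cite{Lar} and \cite{CPJ}, we study a line bundle $A$ on $X$ through its direct image. To a subbundle $W\subseteq \varphi_*A$ of rank $w$ we attach a kernel bundle on $S$, in the manner of Lazarsfeld. The divisibility makes it stable on the generic fibre of $\pi$, and Riemann--Roch then gives
\begin{equation}\label{key}
k\deg W+w\bigl(w-\chi(A)\bigr)\leq p_a(C)+\frac{s-2}{2}(w-1)(k-1-w).
\end{equation}
This is carried out in Section \ref{surface}. The inequality holds for \emph{every} integral curve in the linear systems we consider, so no genericity is needed.

\vskip 3pt

It remains to find such curves over $\FF_p$ with a given geometric genus. Since the surface varies with $g$, the asymptotic Bertini theorems of Poonen \cite{Po} and Erman--Wood \cite{EW} cannot be quoted directly. In Section \ref{sieve} we run their sieve with explicit bounds, and reach every genus by imposing nodes. The three theorems are deduced in Section \ref{conclusion}, by choosing $k$ according to $g$ and $r$.

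\section{Elliptic surfaces and linear series on multisections}\label{surface}

We fix a prime $p$ and an odd integer $s\geq 3$, and set
$$k=k_s:=\frac{p^s+1}{p+1}=1-p+\cdots+p^{s-1}.$$
This number is odd and prime to $p$. Smooth curves are assumed to be projective and geometrically connected, and $\Fr$ denotes the Frobenius element of $\mathrm{Gal}(\kk/\FF_p)$. We write $t$ for the affine coordinate on $\PP^1$, choose a closed point $\Sigma\in \PP^1_{\FF_p}$ of degree $s$ and put $U:=\PP^1\setminus \Sigma$.

\begin{lem}\label{cover}
There exist, over $\FF_p$, an elliptic curve $E$, an \'etale subgroup scheme $G\subseteq E$ with $G(\kk)$ cyclic of order $k$, and a smooth curve $Y$ with a map $\beta:Y\to \PP^1$ which is a $G$-torsor over $U$ and is totally ramified over $\Sigma$.
\end{lem}

\begin{proof}
There is an elliptic curve $E'$ over $\FF_p$ with $p+1$ rational points, see \cite{Wa} Theorem 4.1. Its Frobenius eigenvalues are $\pm\sqrt{-p}$, hence $\#E'(\FF_{p^s})=p^s+1$. The group
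$$H:=(\Fr-1)\,E'(\FF_{p^s})$$
has order $k$, is stable under $\Fr$ and is killed by $1+\Fr+\cdots+\Fr^{s-1}$. It is cyclic. Indeed, if $E'[\ell]\subseteq H$ for a prime $\ell$ dividing $k$, then the Weil pairing shows that $\ell$ divides $p^s-1$. Since $\ell$ is odd and divides $p^s+1$, this is impossible. Set $E:=E'/H$ and let $G$ be the kernel of the dual isogeny $E\to E'$. Then $G(\kk)\cong \Hom(H,\mu_k)$ as Galois modules.

\vskip 3pt

Let $\sigma_i=\Fr^i(\sigma_0)$, for $i\in \mathbb Z/s$, be the geometric points of $\Sigma$. Denote by $\Lambda$ the group of formal sums $\sum a_i\sigma_i$ with $a_i\in \mathbb Z/k$ and $\sum a_i=0$. Kummer theory gives Galois equivariant isomorphisms
$$H^1(U_{\kk},\mu_k)\cong \Lambda \ \ \mbox{ and }\ \ H^1(U_{\kk},G)\cong \Hom(H,\Lambda).$$
Fix an isomorphism of groups $\lambda:H\to \mathbb Z/k$. The homomorphism
$$h\longmapsto \sum_{i\in \mathbb Z/s}\lambda(\Fr^{-i}h)\,\sigma_i$$
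takes values in $\Lambda$ and commutes with $\Fr$. As $H^2(\FF_p,G)=0$, the Hochschild--Serre spectral sequence shows that it comes from a $G$-torsor over $U$. Let $Y$ be the normalization of $\PP^1$ in this torsor. Over $\kk$, it is the cyclic cover $y^k=\prod_i(t-\sigma_i)^{a_i}$, where $a_i=\lambda(\Fr^{-i}h_0)$ for a generator $h_0$ of $H$. Each $a_i$ is prime to $k$, so $Y$ is geometrically connected and totally ramified over each $\sigma_i$.
\end{proof}

By the Hurwitz formula, $Y$ has genus $\gamma:=\frac12(s-2)(k-1)$. The diagonal action of $G$ on $E\times Y$ is free. Thus $S:=(E\times Y)/G$ is a smooth projective surface over $\FF_p$, the quotient map $E\times Y\to S$ is \'etale, and $\chi(\OO_S)=0$. The surface has two fibrations
$$\pi:S\to \PP^1 \ \ \mbox{ and }\ \ \psi:S\to E/G=E'.$$
The fibre $F_v$ of $\pi$ over a closed point $v\in U$ is a smooth curve of genus one. Over a geometric point $\sigma$ of $\Sigma$ we have $\pi^*\sigma=kJ_\sigma$, with $J_\sigma$ smooth. The curve $Y_0:=\psi^{-1}(0)$ is isomorphic to $Y$, and $\pi$ restricts on it to $\beta$. Writing $F$ for the class of a fibre of $\pi$ over a rational point, the classes $F$ and $Y_0$ are nef and
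$$F^2=Y_0^2=K_S\cdot F=0,\qquad Y_0\cdot F=k,\qquad K_S\cdot Y_0=2\gamma-2.$$
For $n\geq 1$ we set
$$L_n:=\OO_S(Y_0)\otimes \pi^*\OO_{\PP^1}(n).$$
A curve $C\in |L_n|$ satisfies $C\cdot J_\sigma=1$, $K_S\cdot C=2\gamma-2$ and $p_a(C)=nk+\gamma$. Finally, let $\Phi$ be the generic fibre of $S_{\kk}\to \PP^1_{\kk}$. It is a curve of genus one over the field $\kk(t)$, and $K_S$ is trivial on it.

\begin{lem}\label{basic}
The surface $S$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item The degree of every divisor on $\Phi$ is divisible by $k$.
\item For each $w\geq 1$ there is a numerically trivial line bundle $\eta$ on $S_{\kk}$ such that $\eta^{\otimes w}$ is non-trivial on $\Phi$.
\item If $T$ is an effective divisor on $\PP^1$ with $\deg T\leq n-s$, then the restriction map $H^0(S,L_n)\to H^0(\pi^*T,L_n)$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $D$ is the closure in $S_{\kk}$ of a divisor on $\Phi$, then $D\cdot F=k\,(D\cdot J_\sigma)$.

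\vskip 3pt
\noindent (ii) Take $\eta:=\psi^*\eta'$, where the order of $\eta'\in \mathrm{Pic}^0(E'_{\kk})$ does not divide $wk$. The map $\Phi\to E'_{\kk(t)}$ has degree $k$, and the norm of $\eta^{\otimes w}|_\Phi$ along it is the non-trivial bundle $\eta'^{\otimes wk}$.

\vskip 3pt
\noindent (iii) It suffices to show that $H^1(S,L_m)=0$ for $m\geq s$. Since $k$ is prime to $p$, this group injects into $H^1\bigl(E\times Y,\OO_E(G)\boxtimes \beta^*\OO(m)\bigr)$. The latter vanishes by the K\"unneth formula, because $km>2\gamma-2$.
\end{proof}

\subsection{Kernel bundles on $S$.}
For the rest of this section we work over $\kk$. Let $C\in |L_n|$ be an integral curve, with normalization $\nu:X\to C\subseteq S$, and let $\varphi:=\pi\circ\nu$. We fix a line bundle $A$ on $X$ and a subbundle $W\subseteq \varphi_*A$ of rank $w\geq 1$. Adjunction gives an evaluation map $\pi^*W\to \nu_*A$, whose source we first enlarge along the multiple fibres.

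\begin{lem}\label{enlarge}
The evaluation map extends to a vector bundle $\cW\supseteq \pi^*W$ which agrees with $\pi^*W$ over $U$ and satisfies
$$c_1(\cW)^2=\ch_2(\cW)=0 \ \ \mbox{ and }\ \ c_1(\cW)\cdot C=k\deg W+s\binom w2.$$
\end{lem}

\begin{proof}
Let $\sigma$ be a point of $\Sigma$. Since $C\cdot J_\sigma=1$, the curve $C$ meets $J_\sigma$ at a single point $x_\sigma$. It is smooth there, and a local equation of $J_\sigma$ restricts to a uniformizer. The stalk $W_\sigma$ is a submodule of $A_{x_\sigma}$. Taking linear combinations with constant coefficients, we find a local basis $u_0,\ldots,u_{w-1}$ of $W$ at $\sigma$ such that $u_i$ vanishes to order at least $i$ at $x_\sigma$. Near $J_\sigma$ we define
$$\cW:=\bigoplus_{i=0}^{w-1}\OO_S(iJ_\sigma)\cdot u_i.$$
The evaluation map extends to $\cW$ by the choice of the basis. The quotient $\cW/\pi^*W$ is the direct sum of the sheaves $\OO_S(iJ_\sigma)/\OO_S$, which have $c_1=iJ_\sigma$ and $\ch_2=\frac12 i^2J_\sigma^2=0$. The formulas follow.
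\end{proof}

Let $\cA\subseteq \nu_*A$ be the image of $\cW$, and define $\cG$ by the exact sequence
\begin{equation}\label{kernel}
0\longrightarrow \cG\longrightarrow \cW\longrightarrow \cA\longrightarrow 0.
\end{equation}
The sheaf $\cA$ has finite colength in $\nu_*A$, so $c_1(\cA)=C$ and $\chi(\cA)\leq \chi(A)$. It is pure of dimension one, hence $\cG$ is a vector bundle of rank $w$.

\vskip 3pt

Stability on the generic fibre is a standard tool on elliptic surfaces, see \cite{Fr}, and in characteristic zero the next statement would follow from Bogomolov's inequality. We give a direct argument which is valid in characteristic $p$.

\begin{lem}\label{bogomolov}
One has $2w\,\ch_2(\cG)\leq c_1(\cG)^2$.
\end{lem}

\begin{proof}
The curve $C$ meets $\Phi$ in one closed point, of degree $k$. Restricting (\ref{kernel}), we see that $\cG_\Phi$ is a subsheaf of $\OO_\Phi^{\oplus w}$ of degree $-k$. Moreover $H^0(\Phi,\cG_\Phi)=0$, since this space is the kernel of $W\to\varphi_*A$ at the generic point of $\PP^1$.

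\vskip 3pt

We claim that every non-zero subsheaf $\cG'\subseteq \cG_\Phi$ has degree at most $-k$. If $w'$ is its rank, a suitable coordinate projection embeds $\cG'$ in $\OO_\Phi^{\oplus w'}$. Thus $\deg \cG'\leq 0$, and equality would make $\cG'$ trivial, contradicting $H^0(\Phi,\cG_\Phi)=0$. The claim now follows from Lemma \ref{basic} (i).

\vskip 3pt

Choose $\eta$ as in Lemma \ref{basic} (ii) and consider a non-zero map $\cG_\Phi\to \cG_\Phi\otimes \eta^{\pm1}$. The degrees of its kernel and its image add up to $-k$, so by the claim the kernel is zero. The determinant is then a non-zero section of the degree zero bundle $\eta^{\pm w}|_\Phi$, contrary to the choice of $\eta$. Hence there is no such map. As $K_S$ is trivial on $\Phi$, we conclude that
$$H^0(S,\cG^\vee\otimes \cG\otimes \eta)=0\ \ \mbox{ and }\ \ H^0(S,\cG^\vee\otimes \cG\otimes \eta^{\vee}\otimes K_S)=0.$$
By Serre duality, $\chi(S,\cG^\vee\otimes \cG\otimes \eta)\leq 0$. Since $\chi(\OO_S)=0$ and $\eta$ is numerically trivial, Riemann--Roch identifies this Euler characteristic with $2w\,\ch_2(\cG)-c_1(\cG)^2$.
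\end{proof}

We can now establish the inequality announced in the Introduction.

\begin{thm}\label{inequality}
Let $X$ be the normalization of an integral curve $C\in |L_n|$. Then (\ref{key}) holds for every line bundle $A$ on $X$ and every subbundle $W\subseteq \varphi_*A$ of rank $w\geq 1$.
\end{thm}

\begin{proof}
By Riemann--Roch, $\ch_2(\cA)=\chi(\cA)+\frac12K_S\cdot C$. From (\ref{kernel}) and Lemma \ref{enlarge} we obtain
$$c_1(\cG)^2=C^2-2c_1(\cW)\cdot C\ \ \mbox{ and }\ \ \ch_2(\cG)\geq -\chi(A)-\tfrac12K_S\cdot C.$$
Lemma \ref{bogomolov} therefore gives
\begin{align*}
k\deg W+s\binom w2&\leq w\chi(A)+\tfrac12\bigl(C^2+w\,K_S\cdot C\bigr)\\
&=w\chi(A)+p_a(C)-w+(w-1)\gamma.
\end{align*}
Substituting $\gamma=\frac12(s-2)(k-1)$ and $s\binom w2=w^2-w+\frac12(s-2)w(w-1)$ yields (\ref{key}).
\end{proof}

\begin{rem}
For a cover $Y\to \PP^1$ with two branch points, $S$ is a decomposable elliptic ruled surface and the error term in (\ref{key}) disappears. Over $\FF_p$ one cannot make do with so few multiple fibres. The normal bundle of $J_\sigma$ has order $k$ and is defined over $\FF_{p^s}$, which forces $k\leq (p^{s/2}+1)^2$.
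\end{rem}

\section{Multisections of every genus over the prime field}\label{sieve}

In this section everything is defined over $\FF_p$. We assume that $s$ is sufficiently large in terms of $p$, and we fix integers $n$ and $\delta$ with
\begin{equation}\label{range}
n\geq 8ps\ \ \mbox{ and }\ \ \frac k4\leq \delta<\frac{5k}4.
\end{equation}
Our aim is to find a curve in $|L_n|$ with exactly $\delta$ nodes. Let $\theta$ be the section of $\OO_S(Y_0)$ cutting out $Y_0$. We identify $H^0(\PP^1,\OO(n))$ with the polynomials in $t$ of degree at most $n$, and write $C_f$ for the divisor of a section $f\in H^0(S,L_n)$. Since $\FF_p$ is perfect, $C_f$ is singular at a closed point $x$ precisely when $f\in \mathfrak m_x^2L_n$.

\vskip 3pt

We first prescribe the curve over the divisor
$$Z:=3(0)+3(1)+3(\infty)+\Sigma+Z',$$
where $Z'$ is the sum of all remaining closed points of $\PP^1$ of degree at most $4$. For large $s$ we have $\deg Z\leq 2s$.

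\begin{lem}\label{nodes}
There is a section $f_Z\in H^0(\pi^*Z,L_n)$ such that every $f\in H^0(S,L_n)$ extending it has the following properties.
\begin{enumerate}[label=(\roman*)]
\item The curve $C_f$ contains no component of $\pi^{-1}(Z)$.
\item The curve $C_f$ has exactly $\delta$ singular geometric points over $Z$, all of them nodes.
\item The function $f/\theta$ is non-constant on the fibre $F_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Trivialize $\OO_{\PP^1}(n)$ along $Z$. Over $\Sigma+Z'$ we take $f_Z:=\theta$. Then $C_f$ meets the reduced fibres over these points in the same reduced schemes as $Y_0$ does, so it is smooth there.

\vskip 3pt

Write $\delta=\delta_0+\delta_1+\delta_\infty$, with summands differing by at most one, and let $v\in\{0,1,\infty\}$. By (\ref{range}), for large $s$ the number $\delta_v$ is large and $k-2\delta_v\geq 2$. By the Hasse--Weil bound, $F_v$ has a closed point $x$ of degree $\delta_v$. Set $N:=\OO_{F_v}(Y_0)$, a line bundle of degree $k$. Since $N(-2x)$ is globally generated, there is a section $a\in H^0(F_v,N)$ with divisor $2x+R$, where $R$ does not contain $x$. Let $R'$ be the reduced divisor formed by the multiple points of $R$. Then
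$$\deg N(-2x-R')=\deg R-\deg R'>0,$$
so the sections of $N(-x)$ take arbitrary values on $x+R'$. Hence there is a section $b\in H^0(F_v,N)$ with a simple zero at $x$ and no zero on $R'$.

\vskip 3pt

Let $\tau$ be a local parameter at $v$. Since $\beta$ is \'etale over $v$, there is an isomorphism $\pi^*(3v)\cong F_v\times \mathrm{Spec}\ \FF_p[\tau]/(\tau^3)$ compatible with $\psi$. On this scheme we take $f_Z:=a+\tau b$. The curve $C_f$ is smooth along $R$, for at each point of $R$ either $a$ has a simple zero or $b$ does not vanish. At a geometric point of $x$, with local parameter $z$ on the fibre, the leading term of $f$ is $z(a_0z+b_0\tau)$ with $a_0b_0\neq 0$. This point is therefore a node. This proves (i) and (ii). Finally (iii) holds because $a$ has a double zero, while the zeros of $\theta$ on $F_0$ are simple.
\end{proof}

\subsection{The sieve.}
Let $\cP$ be the set of sections of $L_n$ extending $f_Z$. It is a non-empty affine space by Lemma \ref{basic} (iii), and we give it the uniform probability measure. Put
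$$m:=\Bigl\lfloor \frac{n}{4p}\Bigr\rfloor,$$
so that $\deg Z\leq 2s\leq m$. We treat separately the closed points of $\PP^1\setminus Z$ of degree less than $m$ and those of degree at least $m$.

\begin{lem}\label{medium}
The probability that $C_f$ has a singular point over a closed point of $\PP^1\setminus Z$ of degree less than $m$ is at most $\frac{3}{16}$.
\end{lem}

\begin{proof}
Let $v\notin Z$ be a closed point of degree $e<m$. Then $e\geq 5$, and we set $Q:=p^e\geq 32$. Since $\deg(Z+2v)\leq 3m\leq n-s$, Lemma \ref{basic} (iii) shows that the restriction of $f\in\cP$ to $\pi^*(2v)$ is uniformly distributed. With $N:=L_n|_{F_v}$, we have an exact sequence
$$0\longrightarrow H^0(F_v,N)\longrightarrow H^0\bigl(\pi^*(2v),L_n\bigr)\longrightarrow H^0(F_v,N)\longrightarrow 0.$$
In particular, $f$ vanishes on $F_v$ with probability $Q^{-k}$.

\vskip 3pt

Suppose that $f$ does not vanish on $F_v$ and that $C_f$ is singular at a closed point $x\in F_v$ of degree $j$ over $\FF_Q$. Then $2j\leq k$, hence $2j<k$, for $k$ is odd. For a point of such a degree, $H^0(F_v,N)$ surjects onto $N|_{2x}$ and onto $N|_x$. By the sequence above, $H^0(\pi^*(2v),L_n)$ surjects onto $L_n/\mathfrak m_x^2L_n$, so $C_f$ is singular at $x$ with probability $Q^{-3j}$. By the Hasse--Weil bound, $F_v$ has at most $2Q^j$ closed points of degree $j$. The probability of a singular point over $v$ is thus at most
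$$Q^{-k}+2\sum_{j\geq 1}Q^{-2j}\leq 3Q^{-2}.$$
There are at most $p^e$ points $v$ of degree $e$, and $\sum_{e\geq 5}3p^{-e}\leq \frac3{16}$.
\end{proof}

For points of large degree we use Poonen's device \cite{Po} of adding $p$-th powers, which changes a function without changing its derivatives.

\begin{lem}\label{high}
The probability that $C_f$ has a singular point over a closed point of $\PP^1\setminus Z$ of degree at least $m$ is at most $11nk\,p^{-m}$.
\end{lem}

\begin{proof}
Let $V$ be the set of these closed points, and let $c\in \FF_p[t]$ be the polynomial cutting out $Z-3(\infty)$. Choose $f_0\in \cP$ and two polynomials $h_1,h_2\in \FF_p[t]$ of degree less than $m$, uniformly and independently, and put
$$f:=f_0+\bigl(t\,(ch_1)^p+(ch_2)^p\bigr)\,\theta.$$
The coefficient of $\theta$ is divisible by $c$ and has degree at most $2pm\leq n-3$. It therefore vanishes on $Z$, and $f$ is uniformly distributed in $\cP$.

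\vskip 3pt

A non-zero invariant vector field on $E$ and the lift of $\frac{d}{dt}$ to $Y$ descend to rational vector fields $\partial_1$ and $\partial_2$ on $S$. The field $\partial_1$ is regular and tangent to the fibres of $\pi$, while the poles of $\partial_2$ are bounded by $\pi^*\Sigma$. The rational functions $u:=f/\theta$ and $u_0:=f_0/\theta$ have poles bounded by $Y_0+nF_\infty$, and
$$\partial_1u=\partial_1u_0,\qquad \partial_2u=\partial_2u_0+(ch_1)^p.$$
Both derivatives are sections of $\OO_S(D)$, where $D:=2Y_0+nF_\infty+\pi^*\Sigma$. This divisor is nef, with $D^2=4(n+s)k\leq 8nk$. By Lemma \ref{nodes} (iii), the restriction of $u_0$ to $F_0$ has a pole, which is necessarily simple. It follows that $\partial_1u_0\neq 0$, and also that $f_0$ does not vanish identically on $Y_0$.

\vskip 3pt

Fix $f_0$. Let $\Gamma_1,\ldots,\Gamma_l$ be those irreducible components of the divisor of $\partial_1u_0\in H^0(S,\OO_S(D))$ which are different from $Y_0$ and either dominate $\PP^1$ or lie over $V$. By Lemma \ref{basic} (i), each satisfies $\Gamma_i\cdot (Y_0+F)\geq k$. Since $D\cdot(Y_0+F)=(n+s+2)k$, we find $l\leq 2n$. If $h$ is a non-zero polynomial of degree less than $m$, then $ch$ does not vanish identically on $\Gamma_i$. So for each $i$, at most one choice of $h_1$ makes $\partial_2u$ vanish identically on $\Gamma_i$. These choices have total probability at most $2np^{-m}$.

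\vskip 3pt

Now fix any other $h_1$. Let $\Xi$ be the set of closed points $x$ of $S$ over $V$ such that either $x\notin Y_0$ and $\partial_1u(x)=\partial_2u(x)=0$, or $x\in Y_0$ and $f_0(x)=0$. This set does not depend on $h_2$, it contains every singular point of $C_f$ over $V$, and
$$\#\Xi\leq \sum_{i=1}^l\Gamma_i\cdot D+L_n\cdot Y_0\leq D^2+nk\leq 9nk.$$
Suppose two choices $h_2$ and $h_2'$ both make the curve singular at $x\in \Xi$. Then $c^p(h_2-h_2')^p\,\theta$ vanishes to order two at $x$. Since $Y_0$ is smooth and $c(x)\neq 0$, the polynomial $h_2-h_2'$ vanishes at $\pi(x)$. This point has degree at least $m$, so $h_2=h_2'$. Thus the probability of a singular point in $\Xi$ is at most $9nk\,p^{-m}$. Adding the two contributions finishes the proof.
\end{proof}

\begin{thm}\label{existence}
Let $s$ be sufficiently large in terms of $p$, and assume (\ref{range}). Then $|L_n|$ contains a geometrically integral curve defined over $\FF_p$ whose singular locus consists of exactly $\delta$ geometric points, all of them nodes.
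\end{thm}

\begin{proof}
We have $k<p^s$ and $m\geq s+\frac n{8p}-1$. Hence $11nk\,p^{-m}\leq 11n\,p^{1-\frac{n}{8p}}$, which is less than $\frac12$ for all $n\geq 8ps$ once $s$ is large. By Lemmas \ref{medium} and \ref{high}, there is a section $f\in \cP$ such that $C:=C_f$ is smooth outside $\pi^{-1}(Z)$. Its singularities are then described by Lemma \ref{nodes}.

\vskip 3pt

Since $C\cdot F=k$, Lemma \ref{basic} (i) shows that exactly one component of $C_{\kk}$ dominates $\PP^1$, and that it has multiplicity one. Any other component would be a fibre over a point outside $Z$. It would meet the horizontal component in a singular point of $C$, which is impossible.
\end{proof}

\section{The Brill--Noether theorem over a finite field}\label{conclusion}

We combine the two preceding sections in the following statement.

\begin{prop}\label{curves}
Let $s$ be odd and sufficiently large in terms of $p$, and let $k=k_s$. For every $g\geq 9psk$ there is a smooth curve $X$ of genus $g$ over $\FF_p$, with a map of degree $k$ to $\PP^1$, having the following property. For each line bundle $A$ on $X_{\kk}$ with $h^0(A)>0$, there is an integer $1\leq w\leq h^0(A)$ such that
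\begin{equation}\label{final}
k\,h^0(A)\leq g+w\,\chi(A)+\frac s2\,w(k-w).
\end{equation}
\end{prop}

\begin{proof}
Choose $n$ such that $\delta:=nk+\gamma-g$ satisfies $\frac k4\leq \delta<\frac{5k}4$. Since $\gamma<sk$, we have $n\geq 9ps-s\geq 8ps$. Let $X$ be the normalization of the curve $C$ provided by Theorem \ref{existence}. It has genus $g$, and $p_a(C)=g+\delta$.

\vskip 3pt

Decompose $\varphi_*A$ into line bundles and let $W$ be the sum of those of non-negative degree. Its rank $w$ satisfies $1\leq w\leq h^0(A)$, and $\deg W=h^0(A)-w$. As $(w-1)(k-1-w)=w(k-w)-(k-1)$, Theorem \ref{inequality} reads
$$k\,h^0(A)\leq g+w\,\chi(A)+\frac s2\,w(k-w)+\delta-\frac{(s-2)(k-1)}2.$$
For $s\geq 5$ we have $\delta\leq \frac12(s-2)(k-1)$, and (\ref{final}) follows.
\end{proof}

We shall use two elementary facts. First, if $d\leq g-1$ and $W^r_d(X)\neq \emptyset$, then some line bundle of degree $d$ has exactly $r+1$ sections. Indeed, if $A$ is effective of degree $d$, then $h^1(A)>0$, so replacing $A$ by $A(x-y)$ for general points $x,y$ lowers $h^0$ by one. Secondly,
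\begin{equation}\label{sizes}
k_{s+2}<p^2k_s\ \ \mbox{ and }\ \ s\leq \log_pk_s+2.
\end{equation}
In particular, for large $y$ the interval $[y,p^2y]$ contains one of the numbers $k_s$ with $s$ odd.

\begin{proof}[Proof of Theorem \ref{hurwitz}]
Take $X$ as in Proposition \ref{curves}, and let $A$ be a line bundle of degree $d$ with $h^0(A)=r+1$. Set $\ell:=r+1-w$, so that $0\leq \ell\leq r$ and $w-\chi(A)=g-d+r-\ell$. Then (\ref{final}) becomes
\[
\rho(g,r-\ell,d)-\ell k\geq -\frac{s-2}2\,w(k-w)\geq -\frac{(s-2)k^2}8. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theta}]
Put $y:=4\sqrt{g/\log_pg}$ and choose $k=k_s$ with $y/p\leq k\leq py$. As $g$ grows so does $s$, and by (\ref{sizes}) we eventually have $s\leq \frac12\log_pg$ and $g\geq 9psk$. Let $X$ be the curve of Proposition \ref{curves}. If $A$ is effective of degree at most $g-1$, then $\chi(A)\leq 0$, and (\ref{final}) gives
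$$h^0(A)\leq \frac gk+\frac{sk}8\leq \frac14\Bigl(\frac yk+\frac ky\Bigr)\sqrt{g\log_pg}\leq \frac14\Bigl(p+\frac1p\Bigr)\sqrt{g\log_pg}.$$
The last coefficient is at most $\frac{5p}{16}<\frac p3$.
\end{proof}

We finish with the proof of the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Set $a:=r+1$ and $b:=g-d+r$. Serre duality exchanges $a$ and $b$, so we may assume $a\leq b$, that is, $d\leq g-1$. We may also assume $b\leq g$, for otherwise $d<r$ and $W^r_d(X)$ is empty for every curve. The hypothesis $ab\geq 10p^3g\log_pg$ then implies $a\geq p^4$ for large $g$.

\vskip 3pt

If $a>\frac p3\sqrt{g\log_pg}$, the curve of Theorem \ref{theta} has $W^r_d(X)=\emptyset$. Suppose therefore that $a\leq \frac p3\sqrt{g\log_pg}$. Then $a^2\leq \frac{ab}{90p}$, so $a\leq \frac b2$. Moreover $g/a$ tends to infinity with $g$. Choose $k=k_s$ with
$$\frac ga\leq k\leq \frac{p^2g}a.$$
By (\ref{sizes}) and $a\geq p^4$, we have $s\leq \log_pg$, hence
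$$sk\leq \frac{p^2g\log_pg}{a}\leq \frac b{10p}\leq \frac g{10p}.$$
Thus Proposition \ref{curves} applies and provides a curve $X$. If $W^r_d(X)\neq \emptyset$, there is a line bundle $A$ with $h^0(A)=a$ and $\chi(A)=a-b\leq -\frac b2$. From (\ref{final}) we obtain
$$g\leq ka\leq g+\frac w2\,(sk-b)<g,$$
a contradiction. Hence $W^r_d(X)=\emptyset$.
\end{proof}

\end{document}
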